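\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\db}[1]{\op{D}^{\op{b}}(\op{coh}#1)}
\newcommand{\fs}[1]{\op{Fuk}^{\rightharpoonup}(#1)}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\title[The Mori Program and HMS for Rational Surfaces]{The Mori Program and Homological Mirror Symmetry for Non-Toric Rational Surfaces}
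\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\renewcommand{\labelenumi}{\emph{\alph{enumi})}}

\begin{abstract}
Ballard, Diemer, Favero, Katzarkov and Kerr conjectured that toric Homological Mirror Symmetry matches the semi-orthogonal decomposition given by a run of the Mori program with the one given by a degeneration of the mirror. They verified this for one run on one toric surface. We prove the corresponding statement for every run on every smooth projective rational surface with an anticanonical cycle, with no positivity assumption. The mirror is the Gross--Hacking--Keel family with its theta function potential.

This class of surfaces is the largest possible. We show that no other smooth projective surface has the derived category of an exact Lefschetz fibration of complex dimension two, even with a $B$-field.
\end{abstract}

\maketitle

\section{Introduction}

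Take a triangle of lines in $\PP^2$ and blow up $r$ distinct points on one side, away from the corners. Call the result $X$. For the ample class $\omega=3bH-\sum a_kE_k$ with $0<a_1<\dots<a_r\ll b$, the construction of Gross, Hacking and Keel \cite{GHK} gives the Landau--Ginzburg (LG) model
\[
 \Big\{x_1x_2x_3=t^{3b}\prod_{k=1}^r(1+t^{-a_k}x_1)\Big\},\qquad W=x_1+x_2+x_3 .
\]
For $r>3$ the surface $X$ is not toric and $-K_X$ is not nef. The function $W$ then has $2r$ critical points, although $K_0(X)$ has rank $r+3$. As $t\to0$, exactly $r+3$ of them converge to the origin, with critical values asymptotic to
\[
 -t^{a_1},\ \dots,\ -t^{a_r},\qquad 3\zeta t^{b}\quad(\zeta^3=1).
\]
The exponents record the Mori program along the ray $\omega+\tau K_X$. The curve $E_k$ is contracted at time $\tau=a_k$, and $\PP^2$ collapses at time $\tau=b$.

For toric varieties, this arrangement of critical values into annuli was found by Diemer, Katzarkov and Kerr \cite{DKK}. It gives a semi-orthogonal decomposition of the Fukaya--Seidel category. Conjecture 1 of \cite{BDFKK} asks for a mirror equivalence which carries it to the decomposition of $\db X$ given by the run. The main theorem of \cite{BDFKK} proves this for one run on a toric blow-up of $\PP^2$ at three infinitely near points. Following a suggestion of Keel, that paper also proposes studying the question for the surfaces of \cite{GHK}. We settle it for all of them.

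A \textbf{Looijenga pair} $(X,D)$ is a smooth projective rational surface over $\C$ with a singular nodal anticanonical curve. Thus $D$ is a cycle of $n\geq1$ rational curves. A run of the Mori program is a sequence
\begin{equation}\label{eq:run}
 X=X_0\to X_1\to\dots\to X_r\to S
\end{equation}
of contractions of $(-1)$-curves, followed by $\PP^2\to\op{pt}$ or by a $\PP^1$-bundle over $\PP^1$. Put $\nu=3$ in the first case and $\nu=2$ in the second. Every run is obtained from a straight line $\gamma(\tau)=\omega+\tau K_X$, with the steps occurring at times $\tau_1<\dots<\tau_{r+1}$ (Lemma~\ref{lem:straight}). It gives a decomposition
\[
 \db X=\langle\mathcal S_1,\dots,\mathcal S_{r+\nu}\rangle
\]
into $r$ exceptional objects and $\nu$ copies of $\db S$.

The class $\omega$ also determines a one-parameter mirror family. Its fiber at $t=0$ is a cycle of $n$ coordinate planes. Let $M_t$ be the part of the fiber over $t$ which lies in a fixed small neighborhood of the origin. Let $W_t$ be the sum of the theta functions of the components of $D$. See Definition~\ref{def:mirror} for details. For a toric pair, $W_t$ is the Hori--Vafa potential.

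\begin{introtheorem}\label{thm:main}
Let $(X,D)$ be a Looijenga pair with a straight line run $\gamma$ of the Mori program. The following hold for all small $t>0$.
\begin{enumerate}
\item The function $W_t$ on $M_t$ is a Lefschetz fibration over a disc. It has one critical value $-t^{\tau_k}(1+o(1))$ for each $1\le k\le r$. The others have the form $c\zeta t^{\tau_{r+1}}(1+o(1))$, where $c\ne0$ is a constant and $\zeta^\nu=1$. Each $\zeta$ occurs once if $\nu=3$ and twice if $\nu=2$.
\item There are a $B$-field $B\in H^2(M_t;\C^*)$ and an equivalence
\[
 \fs{W_t,B}=\langle\mathcal T_1,\dots,\mathcal T_{r+\nu}\rangle\longrightarrow\db X
\]
which restricts to equivalences $\mathcal T_i\to\mathcal S_i$. Here $\mathcal T_i$ is generated by the $i$-th of these $r+\nu$ groups of critical values, along the vanishing paths of Definition~\ref{def:radar}.
\end{enumerate}
\end{introtheorem}

The fibration depends only on $\omega$ and the deformation class of $(X,D)$. The complex structure enters through $B$.

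Every rational surface has runs of the form \eqref{eq:run}, so one would like to drop the hypothesis that $D$ exists. This cannot be done, whichever exact mirror surface one tries.

\begin{introtheorem}\label{thm:converse}
For a smooth projective surface $X$ over $\C$, the following are equivalent.
\begin{enumerate}
\item There is an equivalence $\db X\cong\fs{W,B}$ for some $\Z$-graded exact Lefschetz fibration $W$ with connected fibers of real dimension two, and some $B$-field $B$.
\item There is a curve $D\subset X$ such that $(X,D)$ is a Looijenga pair.
\end{enumerate}
\end{introtheorem}

So whenever a surface has an exact Lefschetz mirror of its own dimension, the refinement by the Mori program holds for every run. Theorem~\ref{thm:converse} says nothing about mirrors of higher dimension.

\subsection{Relation with other work}

Homological Mirror Symmetry for Hirzebruch and del Pezzo surfaces is due to Auroux, Katzarkov and Orlov \cite{AKO1,AKO2}. The idea of discarding critical points which escape to infinity comes from \cite{AKO1}. In the toric setting, Kerr treated weighted blow-ups of surfaces \cite{Ke1} and the components attached to elementary birational cobordisms \cite{Ke2}. Iritani matched the decompositions in $K$-theory for weighted blow-ups of weak Fano toric stacks \cite{Ir}.

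The closest work to ours is that of Hacking and Keating \cite{HK}; see also \cite{Si} for orbifolds. They prove Homological Mirror Symmetry for Looijenga pairs with a distinguished complex structure, and explain that other complex structures should correspond to $B$-fields and non-exact forms. Their Lefschetz fibration is defined abstractly, by prescribing vanishing cycles, so it has no preferred critical values or paths. The content of Theorem~\ref{thm:main} is the computation of the critical values and vanishing cycles of the theta function potential along an arbitrary run. In particular, this potential realizes their fibration (Remark~\ref{rem:HK}).

The passage from vanishing cycles to an equivalence in Section~\ref{sec:B} follows \cite{HK} and rests on \cite{LP1}. It and the growth estimate of Lemma~\ref{lem:growth} are tools, and we claim no novelty for them. The idea of continuing the mirror family across Mori chambers appears in work of Hacking, Keel and Yu \cite{HKY}. Theorem~\ref{thm:converse} combines Seidel's natural transformation out of the Serre functor \cite{Se2} with the classification of objects in \cite{HKK}.

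\subsection{Outline}

Section~\ref{sec:background} collects background. Section~\ref{sec:B} says which vanishing cycles a mirror should have. Section~\ref{sec:A} shows, one wall at a time, that $W_t$ has them. Section~\ref{sec:meet} proves the two theorems and returns to the example of \cite{BDFKK}.

\section{Background}\label{sec:background}

\subsection{Fukaya--Seidel categories}

We follow \cite{Se1}. Let $W$ be a graded exact Lefschetz fibration over a disc, with total space $M$. Its fiber $F$ is a compact surface with boundary, taken over the positive real point of the boundary circle. A distinguished basis of paths, ordered clockwise at that point, has vanishing cycles $V_1,\dots,V_N\subset F$. The monodromy around the boundary circle is $T_{V_1}\circ\dots\circ T_{V_N}$, where $T_V$ is the right-handed Dehn twist.

A class $B\in H^2(M;\C^*)$ lifts to $H^2(M,F;\C^*)=(\C^*)^N$, and a lift puts a rank one local system on each $V_j$. Two lifts differ by a local system on $F$. We write $\fs{W,B}$ for the derived category of the directed subcategory of $\op{Fuk}(F)$ on these objects. It is determined by the graded surface $F$, the isotopy classes of the $V_j$, and $B$. Dividing the basis into consecutive groups gives a semi-orthogonal decomposition.

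\subsection{Punctured tori}

Let $F$ have genus one and $n$ boundary components. A system of \textbf{meridians} is a set of disjoint curves $\mu_1,\dots,\mu_n$ which cut $F$ into a cycle of $n$ pairs of pants. A \textbf{longitude} is a simple closed curve meeting each $\mu_i$ once. Any two longitudes differ by twists along meridians.

Let $D=\sum D_i$ be a cycle of $n$ rational curves. Given an equivalence between $\op{Perf}D$ and the split-closed derived Fukaya category of $F$, we say that an object is \textbf{carried by} a curve $V$ if it corresponds to $V$ with some grading and some rank one local system.

\begin{theorem}[\cite{LP1}; see {\cite[Section 1.3]{HK}}]\label{thm:LP}
Let $L$ be a longitude, and grade $F$ so that $L$ and the $\mu_i$ have winding number zero. There is a quasi-equivalence as above under which $\cO_D$ is carried by $L$, and $\cO_p$ is carried by $\mu_i$ for every smooth point $p$ of $D$ on $D_i$.
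\end{theorem}

Suppose that $G$ and $G'$ are carried by $V$ and $V'$, with $V$ non-separating. The local system on $V$ extends to $F$. So by \cite[Corollary 17.17]{Se1} the spherical twist of $G'$ along $G$ is carried by $T_VV'$, and likewise for inverse twists. The twist along $\cO_p$ is the tensor product with $\cO(p)$. Hence every line bundle of multidegree $(d_i)$ is carried by $\prod T_{\mu_i}^{d_i}L$. If $(X,D)$ is a Looijenga pair and $\eta\in\op{Pic}X$, we put
\[
 T_\eta=\prod_iT_{\mu_i}^{\eta\cdot D_i},\qquad L(\eta)=T_\eta L .
\]

\subsection{The Mori program for Looijenga pairs}

Fix a run \eqref{eq:run}. Let $\pi_k\colon X\to X_k$ be the contraction, and let $D^k=\sum D^k_i$ be the image of $D$, with $n_k$ components. We identify classes with their pullbacks. In particular, $E_k\in\op{Pic}X$ is the class of the $k$-th exceptional curve. This curve has degree one on $D^{k-1}$. Either it meets $D^{k-1}$ transversally at one smooth point, or it is a component of $D^{k-1}$. We call the step \textbf{interior} in the first case and a \textbf{corner} step in the second. In both cases $(X_k,D^k)$ is again a Looijenga pair.

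If $\nu=3$, let $h$ be the class of a line on $X_r$. If $\nu=2$, let $f$ be the class of a fiber and let $h$ be the other generator of the nef cone of $X_r$, so that $h\cdot f=1$.

\begin{definition}
The line $\gamma(\tau)=\omega+\tau K_X$ is a \textbf{straight line run} realizing \eqref{eq:run} if there are $0=\tau_0<\tau_1<\dots<\tau_{r+1}$ such that
\[
 \gamma(\tau)=\omega_k(\tau)+\sum_{j\le k}(\tau-\tau_j)E_j\qquad\text{for }\tau_k\le\tau\le\tau_{k+1}.
\]
Here $\omega_k(\tau)$ is a class on $X_k$ which is ample for $\tau<\tau_{k+1}$ and defines the next map of \eqref{eq:run} for $\tau=\tau_{k+1}$. We take $\omega$ rational, and rescale so that $\omega$ and the $\tau_k$ are integral.
\end{definition}

\begin{lemma}\label{lem:straight}
Every run is realized by a straight line run.
\end{lemma}

\begin{proof}
For $r=0$, take $\omega=-K_X$ on $\PP^2$, and $\omega=-K_X+cf$ with $c\gg0$ on a ruled surface. In general, let $\omega'$ work for $X_1$ and take $\omega=\omega'-\tau_1K_X$. This class is ample for small $\tau_1>0$, because $-K_X$ is ample relative to $X_1$.
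\end{proof}

\section{The $B$-side}\label{sec:B}

\subsection{The Mori program and derived categories}

Let $G_k=\op{Cone}(\cO_X\to\cO_X(E_k))$. It is the derived pullback of the sheaf $\cO(-1)$ on the $k$-th exceptional curve. Put
\[
 (\ell_1,\ell_2,\dots)=\begin{cases}(0,\ h,\ 2h)&\text{if }\nu=3,\\(0,\ f,\ h,\ h+f)&\text{if }\nu=2.\end{cases}
\]
By Orlov's theorems on blow-ups and projective bundles \cite{Or},
\begin{equation}\label{eq:collection}
 G_1,\ \dots,\ G_r,\ \cO(\ell_1),\ \cO(\ell_2),\ \dots
\end{equation}
is a full exceptional collection on $X$. The decomposition attached to the run has $\mathcal S_k=\langle G_k\rangle$ for $k\le r$. For $0\le i<\nu$, its component $\mathcal S_{r+1+i}$ is the pullback of $\db S$ twisted by $\cO(ih)$. For toric $X$ this is the decomposition of \cite{BFK,BDFKK}, for one choice of windows.

\begin{proposition}\label{prop:B}
Let $W$ be a graded exact Lefschetz fibration whose fiber has meridians of winding number zero, indexed in cyclic order by the components of $D$. Suppose that for some longitude $L$ it has the distinguished basis
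\begin{equation}\label{eq:basis}
 T_LL(E_1),\ \dots,\ T_LL(E_r),\ L(\ell_1),\ L(\ell_2),\ \dots
\end{equation}
Then for some $B$ there is an equivalence $\fs{W,B}\to\db X$ taking \eqref{eq:basis} to \eqref{eq:collection}.
\end{proposition}

\begin{proof}
For an exceptional pair $(G,G')$ on $X$, Serre duality gives $\op{Hom}^*(G,G'(-D))=0$. So restriction is an isomorphism
\begin{equation}\label{eq:restrict}
 \op{Hom}_X^*(G,G')\cong\op{Hom}_D^*(G|_D,G'|_D).
\end{equation}
It follows that $\db X$ is the derived category of the directed subcategory of $\op{Perf}D$ on the derived restrictions of \eqref{eq:collection}.

The curve $L$ is a vanishing cycle, so it has winding number zero and Theorem~\ref{thm:LP} applies. Each $\cO(\eta)|_D$ is carried by $L(\eta)$. The pair $(\cO,\cO(E_k))$ is exceptional, with one-dimensional $\op{Hom}^*$. By \eqref{eq:restrict}, $G_k|_D$ is therefore the twist of $\cO(E_k)|_D$ along $\cO_D$, and is carried by $T_LL(E_k)$. The local systems which occur on the curves \eqref{eq:basis} define $B$.
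\end{proof}

\section{The $A$-side}\label{sec:A}

The mirror family is invariant under deformation of $(X,D)$, and the run deforms with the pair. In this section we may therefore take $(X,D)$ very general. Then $X\setminus D$ contains no complete curves \cite[Proposition 4.1]{GHK2}, and the interior $E_k$ are disjoint $(-1)$-curves on $X$. The letter $C$ without a subscript denotes positive constants.

\subsection{Theta functions}

Apply \cite[Proposition 1.3]{GHK} to $X_r$. We obtain a sequence of corner blow-ups $Y\to X$ with a \textbf{toric model}: a contraction to a toric pair of disjoint interior $(-1)$-curves $\Gamma_1,\dots,\Gamma_l$, among which are the interior $E_k$. In this subsection the $D_i$ are the boundary components of $Y$.

Let $\Sigma$ be the cone over the dual graph of the boundary. It has a ray $\rho_i$, with generator $v_i$, for each $D_i$. An integral point $q\in\Sigma$ is a multiple of a divisorial valuation, and we write $G(q)$ for its value on a divisor $G$. The cone spanned by $v_i,v_{i+1}$ has coordinates $x_i,x_{i+1}$ and Laurent monomials $x^m$. Classes $\beta\in H_2(Y)$ are recorded by symbols $z^\beta$. We recall the construction from \cite[Sections 2, 3, 5 and 6.2]{GHK}. It is compatible with corner blow-ups.

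\smallskip
\noindent(G1) Each rational ray $\mathfrak d$ carries a wall function $f_{\mathfrak d}=1+\sum cz^\beta x^{-v}$. Here $0\ne v\in\mathfrak d$, the class $\beta$ is effective, and $G\cdot\beta=G(v)$ for every divisor $G$ supported on the boundary. An interior $(-1)$-curve $E$ meeting $D_i$ contributes a factor $1+z^Ex_i^{-1}$ to $f_{\rho_i}$.

\smallskip
\noindent(G2) A broken line for $q$ comes in from infinity carrying $x^q$. While it carries $cz^\beta x^m$ it moves in the direction $-m\ne0$. On crossing $\rho_i$ its monomial is rewritten using
\[
 x_{i-1}x_{i+1}=z^{D_i}x_i^{-D_i^2}.
\]
On crossing any $\mathfrak d$ it is multiplied by a term of $f_{\mathfrak d}^{\,b}$, where $b$ is the lattice distance from $m$ to the line of $\mathfrak d$. Thus $\beta$ is effective and $G\cdot\beta=G(q)-G(m)$ for boundary divisors $G$, extended linearly from the current cone. The sum of the final monomials of the lines ending at a general point $Q$ is written $\theta_q(Q)$, and $\theta_0=1$.

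\smallskip
\noindent(G3) These series satisfy a multiplication rule $\theta_p\theta_q=\sum N^\beta_{pqv}z^\beta\theta_v$ which does not depend on $Q$. The number $N^\beta_{pqv}$ is the coefficient of $z^\beta x^v$ in $\theta_p(Q)\theta_q(Q)$ for $Q$ near $v$. The algebra with basis $\theta_q$ defines the mirror family. It has charts
\begin{equation}\label{eq:chart}
 x_{i-1}x_{i+1}=z^{D_i}x_i^{-D_i^2}f_{\rho_i},\qquad x_i\ne0 .
\end{equation}
In this chart $\theta_q$ is the sum of the monomials of $\theta_q(Q)$ with no negative power of $x_{i\pm1}$, for $Q$ next to $\rho_i$ on either side; the pure powers of $x_i$ agree on the two sides and are counted once. The relative dualizing sheaf has a generator $\Omega$ equal to $d\log x_i\wedge d\log x_{i+1}$ in each chart.

\smallskip
\noindent(G4) The toric model identifies $\Sigma$ with $\R^2$. Let $m_j$ be the generator of the ray whose divisor meets $\Gamma_j$. The broken lines become those of the scattering diagram generated by the functions $1+z^{-\Gamma_j}x^{m_j}$. Hence, once the factors $1+z^{\Gamma_j}x^{-m_j}$ are removed, all wall terms have $\Gamma_j\cdot\beta\ge0$ for all $j$. Every monomial of a broken line satisfies
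\[
 a_j:=\Gamma_j\cdot\beta\ge0,\qquad m=q+\sum a_jm_j .
\]
Keeping only the terms with $a_j=0$ gives the construction for the surface with $\Gamma_j$ contracted. All coefficients are non-negative integers \cite[Theorem 1.13]{GHKK}.

\smallskip
We also use a theorem of Mandel \cite[Theorem 1.1]{Ma}. After corner blow-ups which make $p$ and $q$ multiples of boundary components, $N^\beta_{pq0}$ is the number of maps from $\PP^1$ of class $\beta$ which send $1$ to a fixed general point and meet the boundary only at $0$ and $\infty$, with contact orders $p$ and $q$.

\begin{lemma}\label{lem:growth}
The coefficient of $z^\beta x^m$ in $\theta_q(Q)$ is at most $C^{|q|+\sum a_j}$, uniformly in $Q$.
\end{lemma}

\begin{proof}
Work in the toric plane. The straight line contributes a term with exponent $-m$ and all $a_j=0$ to $\theta_{-m}(Q)$. No $\theta_v(Q)$ with $v\ne0$ has a constant term. By positivity, our coefficient is at most $N^{\beta'}_{q,-m,0}$ for a class $\beta'$ with $\Gamma_j\cdot\beta'=a_j$.

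Let $\varphi$ be one of the maps counted by this number. It passes through a general point, so the pullback of the logarithmic tangent bundle is globally generated. Its contact points therefore move as the general point moves, and they avoid the $\Gamma_j$. In the torus of the toric model,
\[
 \varphi(\xi)=\varphi(1)\,\xi^q\prod_jP_j(\xi)^{m_j},
\]
where $P_j$ cuts out $\varphi^*\Gamma_j$. The $P_j$ are pairwise coprime, with $\deg P_j=a_j$, $P_j(0)\ne0$ and $P_j(1)=1$.

The curve $\Gamma_j$ lies over a boundary point $\chi_j=e_j$, where $\chi_j$ is a primitive character vanishing on $m_j$. Write $\chi_j\circ\varphi=A_j/B_j$, where $A_j$ and $B_j$ are products of a constant, a power of $\xi$, and a bounded number of the $P_i$. The condition that $\varphi$ passes through $\Gamma_j$, away from the boundary, at the zeros of $P_j$ is
\[
 A_j-e_jB_j=P_jP_j'\qquad\text{for some polynomial }P'_j .
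\]
These are equations of bounded degree in the coefficients of the $P_j$ and $P_j'$, and there are at most $C(|q|+\sum a_j)$ such coefficients. Any solution near the one given by $\varphi$ defines another of the finitely many maps being counted. So that solution is isolated, and B\'ezout's theorem gives the bound.
\end{proof}

\subsection{Degenerations of the mirror family}

The parameter of the mirror of $X$ is a point $z\in\op{Pic}X\otimes\C^*$. We write $s^\eta$ for $\eta\otimes s$, so that $(s^\eta)^\beta=s^{\eta\cdot\beta}$. The potential is $W=\sum\theta_{v_i}$, summed over the components of $D\subset X$. We now continue the family to the Mori chamber of each $X_k$.

Let $C_j\subset X$ be the irreducible curve contracted at step $j$. Then $E_j$ is $C_j$ plus a non-negative combination of $C_1,\dots,C_{j-1}$. Call a tuple $\eta=(\eta_1,\dots,\eta_e)$ of integral classes in $\op{Nef}(X_k)+\sum_{j\le k}\R_{\ge0}C_j$ \textbf{admissible for $X_k$} if
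\[
 \sum_i\eta_i=A+\sum_{j\le k}c_jC_j,\qquad A\text{ ample on }X_k,\quad c_j>0\text{ for }j<k .
\]
Call it \textbf{regular} if also $c_k>0$, or if $k=0$. Put $z=\prod s_i^{\eta_i}$. Let $\eps_j$ be the monomial in $s$ whose exponents are the coefficients of $C_j$ in the $\eta_i$. Rescale the theta functions by
\[
 \vartheta_q=\theta_q\prod_{j\le k\text{ corner}}\eps_j^{-C_j(q)},
\]
and rescale the $x^m$ in the same way. By (G2), this deletes the corner curves $C_j$ from the $\eta_i$. So $z^\beta$ is replaced by a monomial in $s$ of total degree
\[
 d(\beta)=A\cdot\beta+\sum_{j\le k\text{ interior}}c_j\,C_j\cdot\beta .
\]
For the class of a broken line all its exponents are non-negative, by (G2) and (G4). The potential becomes
\begin{equation}\label{eq:W}
 W=W_k+\sum_{j\le k\text{ corner}}\eps_j\vartheta_{v(C_j)},
\end{equation}
where $W_k$ is the sum of the $\vartheta_{v_i}$ over the components of $D^k$.

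The rays of $D^k$ divide $\Sigma$ into $n_k$ quadrants. Let $\|\cdot\|$ be the $\ell^1$-norm in these quadrants, so that $\|q\|=(\pi_k^*D^k)(q)$. By (G2) the family is \textbf{homogeneous}: the fiber over $z$ is identified with the fiber over $\lambda^Dz$ by a map which multiplies $\vartheta_q$ by $\lambda^{\|q\|}$ and $W$ by $\lambda$.

Let $\VV_n$ be the surface obtained from $n$ copies of $\C^2$ by gluing their coordinate axes in a cycle. It is Gorenstein. On $\VV_{n_k}$ the function $W_k$ will be the sum of the two coordinates on each plane.

\begin{proposition}\label{prop:family}
Let $\eta$ be admissible for $X_k$.
\begin{enumerate}
\item The $\vartheta_q$ define a flat deformation of $\VV_{n_k}$ over $\C[[s]]$ with real coefficients. The deformation and each $\vartheta_q$ converge on any bounded part of $\VV_{n_k}$ for small $s$.
\item Along the punctured axis of $D^k_i$ the family has the form
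\[
 x_-x_+=z^{D^k_i}x^au(x,s),
\]
where $a\in\Z$ and $x$ restricts to the coordinate on the axis. We have $u(x,0)=1$, with one exception: if $c_k=0$ and $C_k$ is an interior curve over a point of $D_i^k$, then $u(x,0)=1+x$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that the monomials $z^\beta x^m$ of broken lines for $q$ satisfy
\begin{equation}\label{eq:linear}
 \|m\|+\sum a_j\le C(\|q\|+d(\beta)).
\end{equation}
Suppose for now that $c_j>0$ for all interior $j\le k$. Absorb the wall factor of each such $C_j$ into the gluing relation, using
\begin{equation}\label{eq:absorb}
 z^{D_i}x_i^{-D_i^2}(1+z^{C_j}x_i^{-1})=z^{D_i+C_j}x_i^{-D_i^2-1}(1+z^{-C_j}x_i).
\end{equation}
The gluing relations become those of a corner blow-up of $X_k$. So we may use one pair of coordinates on each quadrant, and the gluing relations inside a quadrant change neither $m$ nor $d$. Three kinds of change remain.
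\begin{itemize}
\item Multiplication by $z^{-C_j}x_i$. This raises $d$ by $c_j\ge1$ and changes $m$ by a bounded amount.
\item Multiplication by another wall term $z^{\beta'}x^{-v}$. The divisor $\pi_k^*D^k$ is a boundary divisor plus a non-negative combination of interior $C_j$. So (G1) and (G4) give $\|v\|\le D^k\cdot\beta'\le Cd(\beta')$.
\item Crossing a ray of $D^k$ with lattice distance $b$. This raises $d$ by at least $b$ and changes $\|m\|$ by at most $Cb$.
\end{itemize}
Hence $\|m\|\le\|q\|+Cd(\beta)$. By (G2), the intersection numbers of $\beta$ with the boundary components of $Y$ obey a bound of the same kind. So do its intersection numbers with the interior $C_j$, $j\le k$, and with $\op{Pic}X_k$, since $\beta$ is effective. These classes span $\op{Pic}Y$, which proves \eqref{eq:linear}. If step $k$ is interior and $c_k=0$, run the argument with $d(\beta)+C_k\cdot\beta$ in place of $d(\beta)$. This is at most $Cd(\beta)$, because a large multiple of $A$ minus $C_k$ is nef.

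By \eqref{eq:linear}, the expansions and products in (G3) have finitely many terms in each degree in $s$. So the identities of (G3) hold over $\C[[s]]$. A broken line with $d=0$ is straight and stays in one quadrant. Thus modulo $s$ the $\vartheta_q$ are the monomials on $\VV_{n_k}$, and the charts \eqref{eq:chart} at the rays of $D^k$ form an \'etale cover of $\VV_{n_k}\setminus\{0\}$. The formula in b) follows from \eqref{eq:absorb}, since all other wall terms have $d>0$.

By Lemma~\ref{lem:growth} and \eqref{eq:linear}, the expansion of $\vartheta_q$ in a chart converges on any compact set for small $s$. So does the right side of \eqref{eq:chart}: after division by $x_{i+1}$, its terms are among those of $\theta_{v_{i-1}}(Q)$ for $Q$ just across $\rho_i$.

It remains to fill in the origin. If $n_k\ge2$, let $y$ be a combination of the summands of $W_k$ with distinct real coefficients. If $n_k=1$, let $y=\vartheta_{(1,1)}$. Then $(W_k,y)\colon\VV_{n_k}\to\C^2$ is finite and flat. So the formal algebra is free over $\C[W_k,y][[s]]$, with a basis of finitely many theta functions. Consider the coordinates, in this basis, of any polynomial in the theta functions. Near a non-zero point of $\C^2$ they can be computed in the convergent charts, so they converge there for small $s$. Hence they converge on any given sphere in $\C^2$ for small $s$. The maximum principle, applied to each coefficient of the series in $s$, gives convergence on the ball. This applies to the multiplication table of the basis and to every $\vartheta_q$.
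\end{proof}

\subsection{The Landau--Ginzburg mirror}\label{sec:LG}

Let $\eta$ be regular, and let $y$ be the function from the last proof. Fix a small $\delta>0$. For small $s$, consider the region
\[
 M(s)=\{|W|\le\delta,\ |y|\le1\}
\]
in the fiber over $s$. On the fibers of $W$ the function $y$ is unramified near $|y|=1$, so $W$ is locally trivial there.

At $s=0$ we have $W=W_k$. Its fiber over $w\ne0$ is a cycle of $n_k$ discs, with nodes on the axes. By Proposition~\ref{prop:family} and the Morse lemma with parameters, the $i$-th node deforms as
\begin{equation}\label{eq:node}
 x_-x_+=z^{D_i^k}g_i(w,s),\qquad g_i(w,0)=w^au(w,0),
\end{equation}
in suitable coordinates. Suppose that $z^{D^k}\ne0$. Then the fibers over $\delta/2\le|w|\le\delta$ are smooth. The fiber $F_k$ over $\delta$ is a torus with $n_k$ boundary components, and the vanishing cycles of the nodes form a system of meridians.

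By \eqref{eq:node}, the monodromy of $F_k$ along a loop $\lambda^{\eta'} z$, $|\lambda|=1$, is $T_{\eta'}$. In the families below, $K_X$ lies in the real span of the $\eta_i$. Homogeneity then identifies the fiber over $(z,\lambda\delta)$ with the fiber over $(\lambda^{K_X}z,\delta)$. So the monodromy $\Phi_k$ around the circle $|w|=\delta$ satisfies
\begin{equation}\label{eq:monodromy}
 \Phi_kL=L(K_{X_k})\qquad\text{for every longitude }L\subset F_k .
\end{equation}

Now take $\eta=(\gamma(\tau_k),\gamma(\tau_{k+1}))$, which is regular. With $t=s_1s_2$ and $\lambda=s_1^{\tau_k}s_2^{\tau_{k+1}}$ we have $t^\omega=\lambda^Dz$. So $M(s)$ is a region in the mirror with parameter $t^\omega$, on which the potential is $W_t=\lambda W$. Fix a small $\kappa>0$. For $0<t\ll\kappa$ put
\[
 M_k^+=M(t/\kappa,\kappa),\qquad M_k^-=M(\kappa,t/\kappa).
\]
Along the arc $s_1s_2=t$ from the first point to the second, the region $M(s)$ shrinks. No singular point of a fiber meets its boundary on the way. Hence $M_k^-\subset M_k^+$ contains all such points, and the fibers of the two regions differ by collars. Transport along the positive real axis matches their meridians.

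\begin{definition}\label{def:mirror}
The \textbf{LG mirror} of $(X,D,\omega)$ is $M_t=M_0^+$ with the function $W_t$.
\end{definition}

For $M_0^+$ the scale $\lambda=\kappa^{\tau_1}$ is independent of $t$. So $M_t$ is cut out by a fixed neighborhood of the origin of $\VV_n$, as in the introduction. The next definition adapts \cite{DKK}.

\begin{definition}\label{def:radar}
Suppose the critical values are as in Theorem~\ref{thm:main} a). The \textbf{radar screen} is the following distinguished basis. All paths start inward along the positive real axis, slightly displaced from each other. For $k\le r$, the $k$-th path leaves the axis just outside radius $t^{\tau_k}$ and reaches its critical value through the lower half plane. The other paths continue until they are just outside the last $\nu$ groups. They turn about the origin through angles $\phi,\phi+2\pi/\nu,\dots$ and then run radially to these groups.
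\end{definition}

\subsection{Divisorial walls}

\begin{proposition}\label{prop:wall}
Let $1\le k\le r$ and let $t$ be small. Then $M_k^+\subset M_{k-1}^-$. The complement is smooth and contains exactly one critical point of $W_t$. This point is non-degenerate, with value $-t^{\tau_k}(1+o(1))$. Transport along the positive real axis embeds $F_k$ in $F_{k-1}$, taking meridians to the corresponding meridians and longitudes to longitudes. For every longitude $L\subset F_k$, the vanishing cycle along the path through the lower half plane is
\[
 V_k=T_LL(E_k).
\]
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:family} to the single class $\gamma(\tau_k)$, with parameter $t$. It is admissible for $X_k$, with $c_k=0$, and $W_t=t^{\tau_k}W$. In this family $M_k^+$ is cut out by a fixed small neighborhood of the origin.

The family used to define $M_{k-1}^-$ is polynomial in $s_1$ to each order in $s_2$, by homogeneity. Setting $s_1=\kappa$ in it gives the present family, up to constant rescalings of $t$ and of the $\vartheta_q$. The $\vartheta_q$ converge in both descriptions, so this identification is analytic. Thus $M_{k-1}^-$ converges as $t\to0$ to a large compact region of $\VV_{n_k}$, lying over a large disc $|W|\le R$. Decreasing $\kappa$ exhausts $\VV_{n_k}$ and only adds collars to the fibers. We can therefore find the critical points outside $M_k^+$ by looking at $t=0$.

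Suppose the step is interior, with center on $D^k_i$. At $t=0$ we have $W=W_k$, whose fibers are singular only on the axes. In \eqref{eq:node}, $g_i(w,0)$ has a simple zero at $w=-1$. There are no other zeros with $w\ne0$ on any axis. So there is exactly one new singular fiber, over a point near $-1$. It has a single Lefschetz singularity, with vanishing cycle $\mu_i$. The fibers $F_k$ and $F_{k-1}$ agree, together with their meridians.

Suppose next that it is a corner step. Now no $g_i(w,0)$ vanishes for $w\ne0$. By \eqref{eq:W}, at $t=0$ the potential differs from $W_k$ on one plane only, where
\[
 W=x_1+x_2+x_1x_2=(x_1+1)(x_2+1)-1 .
\]
This has one critical point, $(-1,-1)$. It is non-degenerate, has value $-1$, and lies off the axes. So it persists for small $t$ and is the only new one.

For $w\neq-1$, the fiber in this plane is a copy of $\C^*$ with coordinate $x_1+1$. It meets the axes at the points $1$ and $w+1$. The meridian of $F_{k-1}$ belonging to $E_k$ is the circle $|x_1|=|x_2|$ in the fiber over $R$. It meets the segment $[1,R+1]$ once. Up to twists along meridians, a longitude of $F_k$ crosses this plane along the segment $[1,w+1]$. So it remains a longitude as $w$ increases to $R$. As $w$ moves from $R$ to $-1$ through the lower half plane, the point $w+1$ traces an arc from $R+1$ to $0$. The vanishing cycle is the boundary of a neighborhood of this arc. It meets $[1,R+1]$ once.

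In both cases, then, $V_k$ meets each longitude $L\subset F_k$ exactly once, so $V_k=T_LT_{V_k}L$. For $\eta\in\op{Pic}X_k$, the curve $L(\eta)$ is the same in $F_k$ and in $F_{k-1}$. The new path comes first in the clockwise order, so $\Phi_{k-1}=T_{V_k}\Phi_k$ on curves in $F_k$. Apply this to the longitude $L(-K_{X_k})$ and use \eqref{eq:monodromy}. We get
\[
 T_{V_k}L=L(K_{X_{k-1}}-K_{X_k})=L(E_k).\qedhere
\]
\end{proof}

\subsection{The last wall}

Take the regular tuple $(h,C_1,\dots,C_r)$ if $\nu=3$, and $(h,f,C_1,\dots,C_r)$ if $\nu=2$. Write the parameters as $s=(s_h,\eps)$ or $s=(s_h,s_f,\eps)$. The parameter $s_h$ has weight $\nu$. The monomials $z^{D_i^r}$ do not involve $\eps$, so we may allow $\eps=0$. The region $M_r^-$ is a member of this family. For it, $s_h$ is a small constant, the other parameters tend to $0$ with $t$, and $W_t$ is a constant multiple of $t^{\tau_{r+1}}W$.

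Let $\bar F$ be the closed torus obtained by capping $F_r$. All meridians have the same class $\mu\in H_1(\bar F)$, up to sign.

\begin{lemma}\label{lem:disc}
The capped fibers have Weierstrass invariants $c_4(s,w)$ and $c_6(s,w)$, which are holomorphic and homogeneous of weights $4$ and $6$. The function
\[
 P=(c_4^3-c_6^2)/z^{D^r}
\]
is holomorphic of weight $N=12-(D^r)^2$, and $P(0,w)$ is a non-zero multiple of $w^N$. If $z^{D^r}\ne0$, the zeros of $P$ are the values with singular fiber, and a simple zero corresponds to a single Lefschetz singularity.
\end{lemma}

\begin{proof}
Each fiber is a branched cover of the disc $|y|\le1$, unramified near the boundary. Extend it to a cover of $\PP^1$ with no further branching except at $\infty$. This gives a proper flat family of connected reduced Gorenstein curves of arithmetic genus one, with a section at infinity.

At $s=0$ the form $\Omega/dW$ is $\pm dx/x(w-x)$ on each line. It is regular and non-zero at infinity. So the dualizing sheaves of these curves are trivial, and this remains true for small $s$. Normalize a generator to equal $d(y^{-1/\deg y})$ at the section. It then has weight $-1$. The section and the generator give a morphism to a family of Weierstrass cubics, which is an isomorphism on smooth fibers. Its invariants have the stated weights. A singular fiber has only rational components, so its cubic is singular too.

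Over $\delta/2\le|w|\le\delta$ the curves are smoothings of a cycle. So $c_4$ is a unit there, and $1/j$ is a unit times the product of the smoothing parameters in \eqref{eq:node}. Thus the discriminant is a unit times $z^{D^r}$ on this open set, and is therefore divisible by $z^{D^r}$ everywhere. The monomial $z^{D^r}$ has weight $(D^r)^2$, which gives the claims about $P$.

Near a simple zero the Weierstrass surface is smooth, with one nodal fiber. Our surface is normal and maps properly and birationally onto it. The map identifies generators of the canonical sheaves, so it contracts no curve. Hence it is an isomorphism.
\end{proof}

We have $N=3$ if $\nu=3$ and $N=4$ if $\nu=2$. The monodromy on $H_1(\bar F)$ around a zero of order $e$ is that of a Kodaira fiber with Euler number $e$. The next lemma lets us pass from homology classes to isotopy classes.

\begin{lemma}\label{lem:real}
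Let $s$ be real, and let $V\subset F_r$ be the vanishing cycle of a Lefschetz singularity along a real segment. If $V\cdot\mu=\pm1$, then $V$ is a longitude.
\end{lemma}

\begin{proof}
Complex conjugation acts on $F_r$. By the real Morse lemma we may take $V$ invariant, and conjugation acts on $V$ as a reflection, freely, or trivially. The nodes in \eqref{eq:node} have real branches, so conjugation acts on a meridian as a reflection. It also reverses the orientation of $F_r$. In the first case $V\cdot\mu=0$. In the second case the intersection points come in pairs, so $V\cdot\mu$ is even.

Hence $V$ is a closed component of the real locus. At $s=0$, the real locus of each disc is cut by the nodes into three segments, two of which reach the boundary. After smoothing, a closed component can follow only the middle segments. So it passes once through each node.
\end{proof}

\begin{proposition}\label{prop:last}
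For small $t$, the function $W_t$ on $M_r^-$ is a Lefschetz fibration. Its critical values form the last $\nu$ groups of Theorem~\ref{thm:main} a). Along the radar screen its vanishing cycles are $L(\ell_1),L(\ell_2),\dots$ for some longitude $L$, after a suitable choice of paths inside each group.
\end{proposition}

\begin{proof}
We may change the signs of $s_h$ and $s_f$ by rotating them, since this will only rotate the groups and braid the points inside a group. For the same reason, the choice of $\phi$ only changes $L$ by a power of $T_h$.

\emph{The case $\nu=3$.} At $\eps=0$, homogeneity shows that $P$ is a multiple of $w^3-cs_h$. By \eqref{eq:monodromy}, the monodromy on $H_1(\bar F)$ around $|w|=\delta$ is $T_\mu^{-9}$. This is not the monodromy of a Kodaira fiber, so $c\ne0$. Thus for small $\eps$ there are three simple zeros, close to the cube roots of $cs_h$.

The constant $c$ is real. Take $s$ real with $cs_h>0$, and let $V$ be the vanishing cycle along the real segment to the positive zero. One turn of $s_h$ rotates the zeros by $2\pi/3$ and acts on $F_r$ by $T_h$. So the radar screen has vanishing cycles $V,T_hV,T_h^2V$. On $H_1(\bar F)$ we have $T_h=T_\mu^3$, and the product of the three twists is $T_\mu^{-9}$. This says that $(T_VT_\mu^3)^3=1$. The matrix $T_VT_\mu^3$ is not the identity and has trace $2-3(V\cdot\mu)^2$. So $V\cdot\mu=\pm1$, and $V$ is a longitude by Lemma~\ref{lem:real}.

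\emph{The case $\nu=2$.} We first locate the zeros of $P$. Set $\eps=0$. Since $f\cdot D^r=2$, the discriminant is divisible by $s_f^2$. At $s_f=0$, the invariants $c_4,c_6$ are homogeneous polynomials in $w$ and $s_h$ with $c_4^3=c_6^2$. So we can write
\[
 c_4=b^2+\alpha s_f+\alpha's_f^2+\cdots,\qquad c_6=b^3+\beta s_f+\beta's_f^2+\cdots,
\]
where all coefficients are polynomials and $b$ is a non-zero multiple of $w^2-cs_h$ for some $c$. The coefficient of $s_f$ in $c_4^3-c_6^2$ vanishes, so $\beta=\frac32b\alpha$. The coefficient of $s_f^2$ is then
\[
 b^2\big(\tfrac34\alpha^2+3b^2\alpha'-2b\beta'\big).
\]
As $P$ has weight $4$, it is a constant multiple of $b^2$ at $s_f=\eps=0$.

Next we show that $c>0$. Keep $s_f=\eps=0$. If $f\cdot D_i^r>0$, the node on the axis of $D_i^r$ is not smoothed. On that axis, homogeneity gives
\[
 W=x+c's_hx^{-1}+O(s_h^2).
\]
The form $\Omega/dW$ is a constant multiple of the generator in Lemma~\ref{lem:disc}, because their ratio has weight zero in a positively graded ring. Its residue at the node is $\pm(x\partial_xW)^{-1}$. For a nodal cubic, the inverse square of the residue is a constant multiple of $c_6/c_4=b$. Since $(x\partial_xW)^2=w^2-4c's_h+O(s_h^2)$, we get $c=4c'$.

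By positivity it is enough to find one broken line contributing to $c'$, on one such axis. If a fiber is a component of $D^r$, then its neighbors are horizontal and the gluing relation at its ray is $x_-x_+=z^f$. Otherwise, blow up a node of $D^r$, with exceptional curve $G$. The fiber through the node is transverse to both branches, since $f\cdot D^r=2$. It becomes an interior $(-1)$-curve of class $f-G$. By (G1), the right side of \eqref{eq:chart} at the ray of $G$ contains the term $z^Gx\cdot z^{f-G}x^{-1}=z^f$. In both cases a broken line carrying $x_-$ can cross the ray and continue with $z^fx_+^{-1}=s_hx_+^{-1}$. So $c>0$.

Fix $s_h>0$ and let $s_f\ne0$ and $\eps$ be small. Then $P$ has two zeros near each of the points $\pm\sqrt{cs_h}$. The residue $b^{-1/2}$ changes sign on a small circle around such a point. So the monodromy around the pair sends $\mu$ to $-\mu$, and has trace $-2$. The Kodaira fibers $I_2$ and $II$ have traces $2$ and $1$. Hence the two zeros are distinct.

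Let $V,V'$ be a distinguished pair of vanishing cycles for the zeros near $\sqrt{cs_h}$, reached along the real axis. The trace of $T_VT_{V'}$ is $2-(V\cdot V')^2$, so $V\cdot V'=\pm2$. The eigenline of $T_VT_{V'}$ is then generated by one of the classes $(V\pm V')/2$. It contains $\mu$, so $V\cdot\mu=\pm1$.

The squared difference of the two zeros is holomorphic in $(s_f,\eps)$ and can vanish only at $s_f=0$. So it is a unit times $s_f^e$ for some $e\ge0$. One turn of $s_f$ applies $e$ half twists to the pair. These take $V$ to a curve whose intersection number with $V$ is $\pm2e$. The same loop acts on $F_r$ by $T_f$, and $V\cdot T_fV=V\cdot T_\mu^2V=\pm2$. Hence $e=1$.

For real parameters and one sign of $s_f$, the two zeros are therefore real. By Lemma~\ref{lem:real}, the vanishing cycle along the real segment to the larger one is a longitude $L$. One half twist drags this segment to the next path in the clockwise order. So the pair has vanishing cycles $L,L(f)$. Finally, one turn of $s_h$ carries the pair through the upper half plane to the other pair, whose vanishing cycles are thus $L(h),L(h+f)$.
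\end{proof}

\section{The Mori program meets Homological Mirror Symmetry on surfaces}\label{sec:meet}

\subsection{Matching the decompositions}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Section~\ref{sec:LG} and Proposition~\ref{prop:wall}, there are inclusions
\[
 M_t=M_0^+\supset M_0^-\supset M_1^+\supset M_1^-\supset\dots\supset M_r^+\supset M_r^- .
\]
No critical point lies between $M_k^+$ and $M_k^-$. Propositions~\ref{prop:wall} and \ref{prop:last} account for all the others, which proves a).

Let $L\subset F_r\subset\dots\subset F_0$ be the longitude of Proposition~\ref{prop:last}. The same two propositions show that the radar screen has the vanishing cycles \eqref{eq:basis}. We give $M_t$ an exact K\"ahler form and grade it by a generator of the relative dualizing sheaf of the family. Near a node \eqref{eq:node}, the induced form on the fiber is a unit times $d\log x_+$. So the meridians have winding number zero. Proposition~\ref{prop:B} gives $B$ and an equivalence taking \eqref{eq:basis} to \eqref{eq:collection}. It takes the generators of each $\mathcal T_i$ to those of $\mathcal S_i$.
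\end{proof}

\begin{remark}
Equivalences commute with mutations, so the theorem also covers other choices of paths. Winding the paths once around a circle just outside the $k$-th critical value applies the Serre functor of $\db{X_{k-1}}$, or its inverse, to the part of the collection inside the circle. A full rotation of the $k$-th annulus alone therefore tensors $\mathcal S_k,\mathcal S_{k+1},\dots$ with $\cO(\pm E_k)$. This is the correspondence between rotations and changes of window described in \cite{BDFKK}.
\end{remark}

\begin{remark}\label{rem:HK}
Hurwitz moves turn \eqref{eq:basis} into $L,L(E_1),\dots,L(E_r),L(\ell_2),\dots$. These are the curves which \cite{HK} assigns to the corresponding full exceptional collection of line bundles. So $W_t$ is a holomorphic model for the abstract fibration constructed there.
\end{remark}

\subsection{Necessity of the anticanonical cycle}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
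Theorem~\ref{thm:main} shows that b) implies a). Assume a). Let $\mathcal B\subset\op{Fuk}(F)$ be the full subcategory on the vanishing cycles with their local systems, and let $\mathcal A\subset\mathcal B$ be the directed subcategory. By uniqueness of enhancements \cite{LO} and by \cite{To}, finite-dimensional modules and bimodules over $\mathcal A$ form the categories $\db X$ and $\db{X\times X}$.

We first find a section of $-K_X$. Poincar\'e duality in Floer cohomology lifts to a quasi-isomorphism of bimodules $\mathcal B\cong\mathcal B^\vee[-1]$; see \cite[(12j)]{Se1} and \cite{Se2}. The resulting composite $\mathcal A\to\mathcal B\to\mathcal A^\vee[-1]$ is zero, because the Hochschild homology of a directed category lies in degree zero. The induced map $\mathcal B/\mathcal A\to\mathcal A^\vee[-1]$ is a quasi-isomorphism. So there is a triangle
\[
 \mathcal A^\vee[-2]\to\mathcal A\to\mathcal B .
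\]
The bimodule $\mathcal A^\vee$ represents the Serre functor. The first map is thus a map $\Delta_*\cO(K_X)\to\Delta_*\cO$, that is, a section $\sigma\in H^0(X,-K_X)$. Let $Z$ be its zero scheme, which for now may be all of $X$. It is not empty, since a surface with trivial canonical bundle has no exceptional objects.

Put a stop on each boundary component of $F$. Then $\op{Fuk}(F)$ embeds in the partially wrapped Fukaya category $\mathcal W$, which has finite-dimensional morphism spaces (see \cite{LP2}). By \cite[Theorem 4.3]{HKK}, the indecomposable objects of $\mathcal W$ are graded arcs and graded closed curves with an indecomposable local system. So they form countably many algebraic families, each parametrized by a point or by the eigenvalue in $\C^*$ of a Jordan block.

Let $\mathsf R\colon\mathcal W\to\db X$ be the Yoneda functor to $\mathcal A$-modules. Let $\mathsf I\colon\db X\to\mathcal W$ be induced by $\mathcal A\subset\mathcal B$. The triangle shows that $\mathsf{RI}(E)$ is the cone of $\sigma\colon E(K_X)\to E$. Let $E$ be an indecomposable $\cO_Z$-module of finite length. Then $\sigma$ kills $E$, so $E=\mathcal H^0(\mathsf{RI}(E))$. Decomposing $\mathsf I(E)$, we find an indecomposable $U\in\mathcal W$ with $E\cong\mathcal H^0(\mathsf RU)$.

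As $U$ runs through one of our families, the $\mathsf RU$ are the derived fibers of an object of $\db{X\times\C^*}$. Its cohomology sheaves are flat away from finitely many points of $\C^*$. We conclude:
\begin{itemize}
\item[$(*)$] With countably many exceptions, the indecomposable $\cO_Z$-modules of finite length lie in countably many flat families of sheaves over open subsets of $\C^*$.
\end{itemize}

Apply $(*)$ to the sheaves $\cO_p$ with $p\in Z$. It shows that $Z$ is covered by countably many points and rational curves. So $\sigma\ne0$, and all components of $Z$ are rational.

Suppose that $Z$ has a singular point which is not a node; this includes points of a non-reduced component. In suitable local coordinates the quadratic part of $\sigma$ is a multiple of $x^2$. So the local ring of $Z$ surjects onto
\[
 \C[x,y]/(x^2,xy^2,y^3).
\]
This algebra is wild, by a theorem of Drozd \cite{Dr}. In particular it has an algebraic family of pairwise non-isomorphic indecomposable modules parametrized by $\C^2$. Those which occur in a given one-parameter family form a constructible subset of dimension at most one. Countably many such subsets cannot cover $\C^2$, and this contradicts $(*)$.

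Thus $Z$ is a nodal anticanonical curve with rational components. Since $X$ has a full exceptional collection, $H^1(X,\cO)=0$. Hence $H^1(X,\cO(-Z))=0$, and $Z$ is connected. It has arithmetic genus one, so it is singular. Finally $H^0(X,2K_X)=0$, so $X$ is rational by Castelnuovo's criterion. Therefore $(X,Z)$ is a Looijenga pair.
\end{proof}

\begin{remark}
The mirrors in \cite{AKO2} are not exact and have closed tori as fibers. The proof above also applies to any directed subcategory on spherical objects of the derived category of an elliptic curve. Indeed, that category is Calabi--Yau of dimension one, and its indecomposable objects form countably many families parametrized by the curve. The conclusion is then that $X$ has a nodal anticanonical curve, which may be smooth. So the blow-up of $\PP^2$ at nine general points has no exact mirror surface, and the blow-up at ten general points has no mirror of either kind.
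\end{remark}

\subsection{An example}

Let $X$ be the toric surface of \cite{BDFKK}, with rays through $(1,0)$, $(2,1)$, $(1,1)$, $(1,2)$, $(0,1)$ and $(-1,-1)$. The run used there contracts the divisors of $(2,1)$, $(1,2)$ and $(1,1)$, in that order. These are three corner steps. For $\omega=3\tau_4h-\sum_{k\le3}\tau_kE_k$ with $\tau_1<\tau_2\ll\tau_3\ll\tau_4$, the potential is
\[
 W_t=x+y+\frac{t^{3\tau_4}}{xy}+t^{-\tau_3}xy+t^{-\tau_3-\tau_2}xy^2+t^{-\tau_3-\tau_1}x^2y .
\]
It has seven critical points, six of which lie in $M_t$. Their values are asymptotic to $-t^{\tau_1}$, $-t^{\tau_2}$, $-t^{\tau_3}$ and $3\zeta t^{\tau_4}$ with $\zeta^3=1$. Theorem~\ref{thm:main} identifies their thimbles with $G_1,G_2,G_3,\cO,\cO(h),\cO(2h)$, which is the case treated in \cite{BDFKK}. It applies in the same way to every other run on $X$, and to every surface obtained from $X$ by blowing up any number of points of its anticanonical cycle.

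\begin{thebibliography}{BDFKK}

\bibitem[AKO1]{AKO1} D.~Auroux, L.~Katzarkov, D.~Orlov, \emph{Mirror symmetry for weighted projective planes and their noncommutative deformations}, Ann. of Math. 167 (2008).

\bibitem[AKO2]{AKO2} D.~Auroux, L.~Katzarkov, D.~Orlov, \emph{Mirror symmetry for del Pezzo surfaces: vanishing cycles and coherent sheaves}, Invent. Math. 166 (2006).

\bibitem[BDFKK]{BDFKK} M.~Ballard, C.~Diemer, D.~Favero, L.~Katzarkov, G.~Kerr, \emph{The Mori program and non-Fano toric homological mirror symmetry}, arXiv:1302.0803.

\bibitem[BFK]{BFK} M.~Ballard, D.~Favero, L.~Katzarkov, \emph{Variation of geometric invariant theory quotients and derived categories}, J. Reine Angew. Math. 746 (2019).

\bibitem[DKK]{DKK} C.~Diemer, L.~Katzarkov, G.~Kerr, \emph{Symplectomorphism group relations and degenerations of Landau--Ginzburg models}, arXiv:1204.2233.

\bibitem[Dr]{Dr} Yu.~Drozd, \emph{Representations of commutative algebras}, Funct. Anal. Appl. 6 (1972).

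\bibitem[GHK1]{GHK} M.~Gross, P.~Hacking, S.~Keel, \emph{Mirror symmetry for log Calabi--Yau surfaces I}, Publ. Math. IH\'ES 122 (2015).

\bibitem[GHK2]{GHK2} M.~Gross, P.~Hacking, S.~Keel, \emph{Moduli of surfaces with an anti-canonical cycle}, Compos. Math. 151 (2015).

\bibitem[GHKK]{GHKK} M.~Gross, P.~Hacking, S.~Keel, M.~Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).

\bibitem[HK]{HK} P.~Hacking, A.~Keating, \emph{Homological mirror symmetry for log Calabi--Yau surfaces}, with an appendix by W.~Lutz, Geom. Topol. 26 (2022).

\bibitem[HKY]{HKY} P.~Hacking, S.~Keel, T.~Y.~Yu, \emph{Secondary fan, theta functions and moduli of Calabi--Yau pairs}, arXiv:2008.02299.

\bibitem[HKK]{HKK} F.~Haiden, L.~Katzarkov, M.~Kontsevich, \emph{Flat surfaces and stability structures}, Publ. Math. IH\'ES 126 (2017).

\bibitem[Ir]{Ir} H.~Iritani, \emph{Global mirrors and discrepant transformations for toric Deligne--Mumford stacks}, SIGMA 16 (2020), 032.

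\bibitem[Ke1]{Ke1} G.~Kerr, \emph{Weighted blowups and mirror symmetry for toric surfaces}, arXiv:math/0609162.

\bibitem[Ke2]{Ke2} G.~Kerr, \emph{Homological mirror symmetry of elementary birational cobordisms}, arXiv:1603.08074.

\bibitem[LP1]{LP1} Y.~Lekili, A.~Polishchuk, \emph{Arithmetic mirror symmetry for genus 1 curves with $n$ marked points}, Selecta Math. 23 (2017).

\bibitem[LP2]{LP2} Y.~Lekili, A.~Polishchuk, \emph{Derived equivalences of gentle algebras via Fukaya categories}, Math. Ann. 376 (2020).

\bibitem[LO]{LO} V.~Lunts, D.~Orlov, \emph{Uniqueness of enhancement for triangulated categories}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Ma]{Ma} T.~Mandel, \emph{Theta bases and log Gromov--Witten invariants of cluster varieties}, arXiv:1903.03042.

\bibitem[Or]{Or} D.~Orlov, \emph{Projective bundles, monoidal transformations, and derived categories of coherent sheaves}, Izv. Ross. Akad. Nauk Ser. Mat. 56 (1992).

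\bibitem[Se1]{Se1} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem[Se2]{Se2} P.~Seidel, \emph{Fukaya $A_\infty$-structures associated to Lefschetz fibrations. I}, J. Symplectic Geom. 10 (2012).

\bibitem[Si]{Si} B.~Simeonov, \emph{Homological mirror symmetry for orbifold log Calabi--Yau surfaces}, arXiv:2602.04866.

\bibitem[To]{To} B.~To\"en, \emph{The homotopy theory of dg-categories and derived Morita theory}, Invent. Math. 167 (2007).

\end{thebibliography}

\end{document}
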